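\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Equivariant log concavity and fusion rules}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
We prove that the irreducible representations of the special linear and symplectic groups are strongly log concave
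in the fusion ring of every level. In particular, the Lam--Postnikov--Pylyavskyy inequalities hold in the quantum cohomology of Grassmannians.
The reason is a polyhedral fusion rule, valid in every rank: fusion coefficients count the lattice points of convex polytopes,
the level imposes a single linear inequality, and log concavity is an inclusion of polytopes.
It follows that the Verlinde numbers of these groups count lattice points of convex polytopes in every genus.
\end{quote}}

\section{Introduction}
Let $G$ be either $SL_{r+1}$ or $Sp_{2r}$, with positive roots $\Phi^+$, highest root $\theta$,
fundamental weights $\omega_1,\ldots,\omega_r$, and $\rho=\sum\omega_i$. For a weight $\la=\sum\la_i\omega_i$, put
$$\la_{[i,j]}:=\la_i+\cdots+\la_j\qquad\text{and}\qquad |\la|:=\la_{[1,r]}=\langle\la,\theta^\vee\rangle.$$
For dominant $\la$, let $V_\la$ be the irreducible representation with highest weight $\la$. Two rings with distinguished bases will concern us.
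\begin{itemize}
\item The representation ring of $G$ has basis $\{[V_\la]\}$ and structure constants $c_{\la\mu}^\nu$.
\item The {\bf fusion ring} of level $\ell$ has basis $\{[V_\la] : |\la|\leq\ell\}$. Its structure constants $N_{\la\mu}^\nu(\ell)$,
the {\bf fusion coefficients}, are the dimensions of the spaces of three-point conformal blocks \cite{TUY}.
\end{itemize}
We have $N_{\la\mu}^\nu(\ell)=c_{\la\mu}^\nu$ for $\ell\gg0$. In general, a fusion coefficient is an alternating sum of tensor product multiplicities.

\begin{remark}\label{GW}
The fusion coefficients of $SL_n$ are the Gromov--Witten invariants of Grassmannians \cite{Wi,KS}. More precisely,
let $\la,\mu,\nu$ be partitions inside an $n\times\ell$ box whose sizes make the term $q^d\sigma_\nu$ possible in the quantum product
$\sigma_\la*\sigma_\mu$ on $\operatorname{Gr}(n,n+\ell)$. Its coefficient is $N_{\la\mu}^{\nu'}(\ell)$, where partitions are read as weights of $SL_n$
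and $\nu'$ depends only on $\nu$ and $d$. The same numbers are branching multiplicities for Hecke algebras of symmetric groups at roots of unity \cite{GW}.
\end{remark}

Matherne, Miyata, Proudfoot, and Ramos \cite[Remark 2.4]{MMPR} call a sequence $(a_i)$ in a partially ordered ring {\bf strongly log concave}
if $a_ja_k-a_ia_l\geq0$ whenever $i\leq j\leq k\leq l$ and $j+k=i+l$. In a representation ring, this is strong equivariant log concavity.
They verify it by computer in low degrees for the cohomology of several configuration spaces, and they note the absence of a natural map that would explain it
\cite[Remark 3.16]{MMPR}. We do not address their conjectures on configuration spaces. We establish the property, in all degrees and with such an explanation,
for fusion rings, in which an element is non-negative if all of its coefficients are.

Write $(\la,\mu)\preceq(\la',\mu')$ if $\la+\mu=\la'+\mu'$ and $\la'_{[i,j]}$ lies weakly between $\la_{[i,j]}$ and $\mu_{[i,j]}$ for all $i\leq j$.

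\begin{theorem}\label{lc}
Let $\la,\mu,\nu$ be dominant weights with $|\la|,|\mu|,|\nu|\leq\ell$. If $(\la,\mu)\preceq(\la',\mu')$, then
$$N_{\la\mu}^\nu(\ell)\leq N_{\la'\mu'}^\nu(\ell).$$
In particular, for any weights $\la$ and $\eta$, the sequence $[V_{\la+i\eta}]$ is strongly log concave in the fusion ring of level $\ell$,
where terms that are not basis elements are read as zero.
\end{theorem}

\begin{corollary}\label{quantum}
Let $\la,\mu,\la',\mu'$ be partitions inside an $n\times\ell$ box with $\la+\mu=\la'+\mu'$. Suppose that the difference of any two parts of $\la'$
lies weakly between the corresponding differences for $\la$ and $\mu$. Then $\sigma_{\la'}*\sigma_{\mu'}-\sigma_\la*\sigma_\mu$
has non-negative coefficients in the quantum cohomology of $\operatorname{Gr}(n,n+\ell)$.
\end{corollary}

The study of such inequalities in the representation ring goes back to Okounkov \cite{Ok} and Lam--Postnikov--Pylyavskyy \cite{LPP}.
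For $SL_{r+1}$ and $\ell\gg0$, Theorem \ref{lc} is the Lam--Postnikov--Pylyavskyy conjecture, proved by Speyer \cite{Sp}
and extended to skew shapes by Le and Nguyen \cite{LN}. For $Sp_{2r}$ and $\ell\gg0$, it contains the symplectic case of a conjecture of Chari--Fourier--Sagaki \cite{CFS}.
Our subject is the case of finite level, which does not follow formally from these statements because of the signs.

Speyer's proof starts from hives, which express $c_{\la\mu}^\nu$ as the number of lattice points in a convex polytope \cite{KT};
similar polytopes exist in all types \cite{BZ}. Whether the same is true of fusion coefficients is an old question, going back at least to \cite{KMSW}.
Polyhedral fusion rules were found for $SL_2$, $SL_3$, $SL_4$, and $Sp_4$ \cite{BMW,BCM,RW}, and we know of none in higher rank.
(For $SL_{r+1}$ there is a positive rule in terms of puzzles \cite{BKPT}, and an asymptotic formula as a sum of volumes of many polytopes \cite{FT}.)
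Our main theorem answers the question in every rank.

Let $\Lambda$ be the lattice of triples $(\la,\mu,s)$, where $\la$ and $\mu$ are weights and $s\in\Z^{\Phi^+}$. Put
$\wt(s):=\sum s_\alpha\alpha$, let $\one:=(1,\ldots,1)\in\Z^{\Phi^+}$, and let $\kappa:=(2\rho,2\rho,\one)\in\Lambda$.

\begin{theorem}\label{polytope}
There is a rational polyhedral cone $\cC\subset\Lambda_\R$, on which $s\geq0$, with the following properties.
\begin{enumerate}
\item For all dominant $\la,\mu,\nu$ with $|\la|,|\mu|,|\nu|\leq\ell$, the fusion coefficient $N_{\la\mu}^\nu(\ell)$ is the number of lattice points in the polytope
$$P_{\la\mu}^\nu(\ell):=\big\{s \;\big|\; (\la,\mu,s)\in\cC,\ \ \wt(s)=\la+\mu-\nu,\ \ s_\theta\leq\ell-|\nu|\big\}.$$
\item The cone $\cC$ is cut out by integral linear forms that take the value $1$ at $\kappa$.
\item If $(\la,\mu)\preceq(\la',\mu')$, then $P_{\la\mu}^\nu(\ell)\subset P_{\la'\mu'}^\nu(\ell)$. In particular, $P_{\la\mu}^\nu(\ell)=P_{\mu\la}^\nu(\ell)$.
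\end{enumerate}
\end{theorem}

Thus one cone serves for all levels. Its lattice points index the irreducible summands of the tensor products $V_\la\otimes V_\mu$,
and the level at which a summand first appears is the linear function $s_\theta+|\nu|$.

\begin{corollary}\label{genus}
Fix $g$ and $k$ with $2g-2+k>0$. There is a rational polyhedral cone, with a linear map to the space of tuples $(\la^1,\ldots,\la^k,\ell)$,
whose fiber over each tuple of dominant weights of level at most $\ell$ is a polytope with the following property.
Its number of lattice points is the dimension of the corresponding space of conformal blocks on a curve of genus $g$ with $k$ marked points.
\end{corollary}

For $SL_2$, polytopes of this kind were found by Jeffrey and Weitsman \cite{JW}, and for $SL_3$ by Manon \cite{Man3}.
We also obtain a normal Gorenstein toric degeneration of the algebra of three-point conformal blocks (Corollary \ref{toric}).

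\begin{remark}
We define $\cC$ by an explicit linear algebra problem, but we give a closed list of its inequalities only for $SL_3$, in the appendix.
The orthogonal and exceptional groups are not treated here.
\end{remark}

Our approach to Theorem \ref{polytope} is to realize conformal blocks as polynomials on the group of unitriangular matrices and to record their leading monomials.
We use a lexicographic order that starts in the corner of the matrix. It reads off the level, and it is unaffected by matrix inversion, which exchanges $\la$ and $\mu$.
The difficulty is to show that the leading exponents fill out a polyhedral cone. We reduce modulo a large prime and use the trace of Frobenius to show that
one may subtract $\kappa$ from any interior lattice point. A lemma of Thurston then produces the inequalities.

Several ingredients have precedents. Orders of this kind give the Feigin--Fourier--Littelmann--Vinberg polytopes of a single representation \cite{FFL,Ki}.
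The minors in Lemma \ref{minors} are modeled on the Frobenius splittings of Lauritzen and Thomsen \cite{LT,Th}, and the compatibility of the trace
with leading terms was exploited by Knutson \cite{Kn}. The idea of combining the symmetry in $\la$ and $\mu$ with a discrete convexity property is Speyer's \cite{Sp}.

\section{Leading monomials}\label{sec:leading}
Let $m$ be the size of the matrices in $G$, so that $m=r+1$ or $m=2r$. In the symplectic case, put $\bar a:=m+1-a$, and use the form that pairs
the basis vectors numbered $a$ and $\bar a$ to $1$ for $a\leq r$. Let $U\subset G$ be the group of upper unitriangular matrices.
The simple root vectors are $e_i=E_{i,i+1}$, except that $e_i=E_{i,i+1}-E_{\overline{i+1},\bar i}$ for $i<r$ in the symplectic case.
We have $e_\theta=E_{1m}$. Put $u_i(t):=1+te_i$.

The ring $\Q[U]$ is graded by the root lattice. The matrix entry $x_{ab}$ has weight $\epsilon_a-\epsilon_b$, where $\epsilon_{\bar a}=-\epsilon_a$ in the symplectic case.
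A {\bf cell} is a pair $(a,b)$ with $1\leq a<b\leq m$, subject to $a+b\leq m+1$ in the symplectic case.
Cells correspond bijectively to positive roots. The entries $x_\alpha$ in the cells identify $U$ with an affine space, and they do so over $\Z$.

Declare that $x_{ab}>x_{a'b'}$ if $a<a'$, or if $a=a'$ and $b>b'$, and order the monomials $x^s=\prod x_\alpha^{s_\alpha}$ lexicographically.
The largest variable is $x_\theta=x_{1m}$. The order on variables refines the dominance order on positive roots, which has the following consequence.
\begin{equation}\label{triangular}
\text{A polynomial of weight $\alpha\in\Phi^+$ is a multiple of $x_\alpha$ plus a polynomial in smaller variables.}
\end{equation}

For a polynomial $f$ on $U$, put
$$L_i(f):=\deg_t f(u_i(t)x)\qquad\text{and}\qquad R_i(f):=\deg_t f(xu_i(t)),$$
and let
$$M(\la,\mu):=\{f\in\Q[U] \mid L_i(f)\leq\la_i \text{ and } R_i(f)\leq\mu_i \text{ for all } i\}.$$
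This space is graded by weight, and it is nonzero exactly when $\la$ and $\mu$ are dominant. We define
$$S:=\{(\la,\mu,s)\in\Lambda \mid x^s \text{ is the leading monomial of a nonzero element of } M(\la,\mu)\}.$$
Since $M(\la,\mu)\cdot M(\la',\mu')\subset M(\la+\la',\mu+\mu')$, the set $S$ is a semigroup.
It contains $(\la,\mu,0)$ for all dominant $\la$ and $\mu$. For any $s\in\N^{\Phi^+}$, it contains $(\la,\mu,s)$ once $\la$ and $\mu$ are large enough.
In particular, $S$ generates the group $\Lambda$. We define $\cC$ to be the closed convex cone spanned by $S$.

We will use the following two results. The first is due to Parthasarathy--Ranga Rao--Varadarajan \cite{PRV}.
The second was conjectured by Walton and deduced by Feingold and Fredenhagen \cite{FF} from a theorem of Frenkel and Zhu.
We write $v_\mu$ for a highest weight vector of $V_\mu$, and $W[\eta]$ for a weight space of $W$.

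\begin{theorem}\label{known}
Let $\la,\mu,\nu$ be dominant.
\begin{enumerate}
\item For any finite dimensional representation $W$, taking the coefficient of $v_\mu$ identifies the space of highest weight vectors of weight $\nu$ in $W\otimes V_\mu$ with
$$\{w\in W[\nu-\mu] \mid e_i^{\mu_i+1}w=0 \text{ for all } i\}.$$
\item If $|\la|,|\mu|,|\nu|\leq\ell$, then
$$N_{\la\mu}^\nu(\ell)=\dim\{v\in V_\la[\nu-\mu] \mid e_i^{\mu_i+1}v=0 \text{ for all } i, \text{ and } e_\theta^{\ell-|\nu|+1}v=0\}.$$
\end{enumerate}
\end{theorem}

For $v\in V_\la$, let $f_v(x)$ be the coefficient of $v_\la$ in $xv$. The map $v\mapsto f_v$ identifies $V_\la$ with
$\{f \mid L_i(f)\leq\la_i \text{ for all } i\}$ \cite{Zh}. This is dual to the usual presentation of $V_\la^*$ as a module generated by its lowest weight vector.
The action of $U$ becomes right translation, and vectors of weight $\la-\beta$ become polynomials of weight $\beta$.

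\begin{lemma}\label{count}
If $\la,\mu,\nu$ are dominant and $|\la|,|\mu|,|\nu|\leq\ell$, then
$$N_{\la\mu}^\nu(\ell)=\#\{s \mid (\la,\mu,s)\in S,\ \wt(s)=\la+\mu-\nu,\ s_\theta\leq\ell-|\nu|\}.$$
\end{lemma}

\begin{proof}
The operator $e_\theta$ acts on $\Q[U]$ as $\partial/\partial x_\theta$. So the space in Theorem \ref{known}(2) consists of the elements of $M(\la,\mu)$
that have weight $\la+\mu-\nu$ and degree at most $\ell-|\nu|$ in $x_\theta$. Its dimension is the number of its leading monomials.
Since $x_\theta$ is the largest variable, a polynomial has the same degree in $x_\theta$ as its leading monomial.
\end{proof}

\begin{lemma}\label{symmetry}
If $(\la,\mu,s)\in S$, then $(\mu,\la,s)\in S$.
\end{lemma}

\begin{proof}
Replacing $f(x)$ by $f(x^{-1})$ exchanges $L_i$ and $R_i$. Inversion preserves weights and has derivative $-1$ at the identity.
By \eqref{triangular}, it therefore takes $x_\alpha$ to $-x_\alpha$ plus a polynomial in smaller variables, so it preserves leading monomials.
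\end{proof}

We next construct some elements of $S$. Let $d_c\in\N^{\Phi^+}$ be the indicator function of the set of cells $(a,b)$ with $a+b=c$.
For both groups, $d_c$ is nonzero exactly when $3\leq c\leq 2r+1$. We use the convention $\omega_0=\omega_{r+1}=0$.

\begin{lemma}\label{minors}
The semigroup $S$ contains $A_i:=(\omega_i,\omega_i,d_{2i+1})$ for $1\leq i\leq r$. It also contains
$$B_i:=(\omega_i,\omega_{i+1},d_{2i+2})\qquad\text{and}\qquad B_i':=(\omega_{i+1},\omega_i,d_{2i+2})$$
for $0\leq i\leq r$.
\end{lemma}

\begin{proof}
For $3\leq c\leq 2r+1$, let $\Delta_c$ be the minor with consecutive rows and columns whose antidiagonal consists of the cells with $a+b=c$.
Its last row is $i=\lfloor (c-1)/2\rfloor$ and its first column is $j+1$, where $j=\lceil (c-1)/2\rceil\leq r$.

Every entry of $\Delta_c$ other than the one in its northeast corner has smaller weight than that corner in the dominance order,
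and so involves only smaller variables. Expanding at this corner and repeating, we see that the leading monomial of $\Delta_c$ is $x^{d_c}$.

Multiplying by $u_k(t)$ on the left adds a multiple of row $k+1$ to row $k$, and possibly changes a row numbered above $r$.
This leaves $\Delta_c$ unchanged unless $k=i$, in which case the result has degree at most one in $t$.
Multiplying by $u_k(t)$ on the right adds a multiple of column $k$ to column $k+1$. In the symplectic case with $k<r$, it also adds a multiple of column $\bar k-1$ to column $\bar k$.
The second operation never changes $\Delta_c$, because $\bar k-1\geq r+1\geq j+1$. The first changes it only if $k=j$, and then with degree at most one.
Thus $\Delta_c\in M(\omega_i,\omega_j)$.

This accounts for the $A_i$, and for $B_i$ with $0<i<r$. The constant function gives $B_0$ and $B_r$, and Lemma \ref{symmetry} gives the $B_i'$.
\end{proof}

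\begin{lemma}\label{slack}
For each $j$, there is an element $(\la,\mu,\one)\in S$ such that $\la_i=2$ for all $i\geq j$, $\mu_j=1$, and $\mu_i=2$ for all $i>j$.
\end{lemma}

\begin{proof}
Let $G^{(k)}\subset G$ be the subgroup with simple roots numbered $k,\ldots,r$. It acts on the coordinates $k,\ldots,m$, or on $k,\ldots,\bar k$ in the symplectic case.
Put $U^{(k)}:=U\cap G^{(k)}$. We prove the statement for $G^{(k)}$ by downward induction on $k\leq j$.
For $k=j$, the product of all of the minors $\Delta_c$ for the group $G^{(j)}$ has leading exponent $\one$ and lies in $M(2\rho-\omega_r,2\rho-\omega_j)$, which suffices.

Now let $k<j$, and let $f'\in M(\la,\mu)$ be a polynomial on $U^{(k+1)}$ as in the statement. For the rest of the proof, weights and representations are those of $G^{(k+1)}$.
We may assume that $f'$ is homogeneous, necessarily of weight $2\rho$. Put $\nu:=\la+\mu-2\rho$. Then $\nu_j=1$ and $\nu_i=2$ for $i>j$.
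By increasing $\mu_i$, we may make $\nu_i$ as large as we like for $k<i<j$.
Write $f'=f_v$. By Theorem \ref{known}(1), there is an equivariant map $\psi:V_\nu\to V_\la\otimes V_\mu$ such that the coefficient of $v_\mu$ in $\psi(v_\nu)$ is $v$.

A matrix $x\in U^{(k)}$ is determined by its image $x'\in U^{(k+1)}$ and by the entries $y_b:=x_{kb}$ in the cells of row $k$.
Left multiplication by $h\in U^{(k+1)}$ takes $(y,x')$ to $(y,hx')$, and right multiplication takes it to $(yh,x'h)$.
The linear action $y\mapsto yh$ extends to $G^{(k+1)}$. Define
$$g:=\prod_b y_b\quad\text{for $SL_{r+1}$},\qquad\qquad g:=\Big(\sum_{b=j}^r y_by_{\bar b}\Big)\prod_{b\neq j,\bar j}y_b\quad\text{for $Sp_{2r}$}.$$
In both cases, $g$ has weight zero and leading monomial $\prod_b y_b$.
In the first case, $R_i(g)=1$ for all $i>k$. In the second, the sum is invariant under $u_i(t)$ for $j\leq i<r$, and it has degree one for $i=r$.
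It follows that $R_j(g)\leq1$ and that $R_i(g)\leq2$ for $i>j$. So in both cases we may assume that $R_i(g)\leq\nu_i$ for all $i>k$.

Let $W$ be the space of polynomials in $y$ of the same degree as $g$. By Theorem \ref{known}(1), there is a highest weight vector
$$g\otimes v_\nu+\sum_n g_n\otimes w_n\in W\otimes V_\nu,$$
where the $w_n$ are weight vectors of weight lower than $\nu$.
Regard it as a $U^{(k+1)}$-equivariant map $V_\nu^*\to W$. Since $V_\nu^*$ is generated by its lowest weight vector, we may take each $g_n$ to be
a linear combination of images of $g$ under nonempty products of the $e_i$. Each $e_i$ acts by a derivation that replaces variables with smaller variables,
so all monomials of $g_n$ are smaller than $\prod_b y_b$.

Apply $1\otimes\psi$ and take the coefficient of $v_\mu$. By Theorem \ref{known}(1), the resulting element of $W\otimes V_\la$ is killed by $e_i^{\mu_i+1}$ for all $i>k$.
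As a function on $U^{(k)}$, it has the form
$$f=g(y)f'(x')+\sum_n g_n(y)f_n(x'),$$
and it satisfies $L_i(f)\leq\la_i$ and $R_i(f)\leq\mu_i$ for all $i>k$. The variables $y_b$ are larger than the entries of $x'$, so $f$ has leading exponent $\one$.
We complete the induction by choosing $\la_k$ and $\mu_k$ large enough.
\end{proof}

\section{Frobenius and convexity}
Our goal in this section is to show that $\cC$ is polyhedral and that $S=\cC\cap\Lambda$. We begin with the linear forms that are non-negative on $S$.
For a linear form
$$\phi(\la,\mu,s)=\sum_i\gamma_i\la_i+\sum_i\gamma_i'\mu_i+\sum_\alpha w_\alpha s_\alpha,$$
put $\delta_i:=\gamma_i-\gamma_i'$ for $1\leq i\leq r$, and put $\delta_0=\delta_{r+1}=0$.

\begin{proposition}\label{forms}
Suppose that $\phi$ is non-negative on $S$. Then
\begin{equation}\label{variation}
\phi(\kappa)\geq\frac12\sum_{i=0}^r|\delta_i-\delta_{i+1}|,
\end{equation}
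and $\phi(\kappa)>0$ unless $\phi=0$. In particular, $\kappa$ lies in the interior of $\cC$.
\end{proposition}

\begin{proof}
In the notation of Lemma \ref{minors}, we have
$$\kappa=\sum_{i=1}^rA_i+\frac12\sum_{i=0}^r(B_i+B_i').$$
The numbers $\phi(B_i)$ and $\phi(B_i')$ are non-negative, and their difference is $\delta_i-\delta_{i+1}$. This proves \eqref{variation}.

Suppose that $\phi(\kappa)=0$. Then $\gamma=\gamma'$ by \eqref{variation}, and $\gamma_j\geq0$ because $(\omega_j,0,0)\in S$.
If $\gamma_i=0$ for all $i<j$, then the value of $\phi$ on the element of Lemma \ref{slack} is $\phi(\kappa)-\gamma_j$, which forces $\gamma_j=0$.
By induction, $\gamma=\gamma'=0$. Every $s\in\N^{\Phi^+}$ occurs in some element of $S$, so each $w_\alpha$ is non-negative.
Their sum is $\phi(\kappa)=0$, so $\phi=0$.
\end{proof}

The definitions of $L_i$, $R_i$, and $M(\la,\mu)$ make sense over $\F_p$. The {\bf trace} is the linear map $\Tr:\F_p[U]\to\F_p[U]$ given by
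$$\Tr(x^s):=\begin{cases}x^{s'}&\text{if $s=ps'+(p-1)\one$ with $s'\in\N^{\Phi^+}$,}\\ 0&\text{otherwise.}\end{cases}$$
This is the Cartier operator on top degree forms, written in terms of the volume form $\bigwedge dx_\alpha$.
It is therefore given by the same formula in any polynomial coordinate system with the same volume form \cite[Section 1.3]{BK}.

\begin{lemma}\label{trace}
If $\Tr(h)\neq0$, then $L_i(\Tr h)\leq(L_i(h)-p+1)/p$, and similarly for $R_i$.
\end{lemma}

\begin{proof}
Each $x\in U$ is uniquely of the form $u_i(t)x'$ with $x'_{i,i+1}=0$. Take $t=x_{i,i+1}$ and the remaining cell entries of $x'$ as new coordinates.
Each new coordinate has the same weight and the same linear term as the corresponding old one. By \eqref{triangular}, the change of coordinates is unitriangular,
so it preserves the volume form. In the new coordinates, $L_i$ is the degree in $t$, and the inequality is clear from the formula for the trace.
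For $R_i$, use the factorization $x'u_i(t)$.
\end{proof}

The following proposition is the key step.

\begin{proposition}\label{subtract}
If $z\in\Lambda$ lies in the interior of $\cC$, then $z-\kappa\in S$.
\end{proposition}

\begin{proof}
Choose a finite subset $A\subset S$ that generates the group $\Lambda$ and spans a cone containing $z$ in its interior.
Every lattice point of this cone is the sum of an element of $\N A$ and an element of a fixed finite subset of $\Lambda=\Z A$.
Hence there is an element $z_0\in\N A$ such that $\N A$ contains every lattice point of $z_0+\R_{\geq0}A$.
It follows that $pz-\kappa\in\N A$ for all large $p$.

For each element of $A$, fix a polynomial with integer coefficients, homogeneous for the grading by weight, that witnesses its membership in $S$.
Write $z=(\la,\mu,s)$, and let $p$ be a large prime that divides none of the leading coefficients of these polynomials.
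A suitable product of their reductions is a homogeneous polynomial $h\in\F_p[U]$ with leading monomial $x^{ps-\one}$ such that
$$L_i(h)\leq p\la_i-2\qquad\text{and}\qquad R_i(h)\leq p\mu_i-2.$$
Since $ps-\one=p(s-\one)+(p-1)\one$, the trace takes this leading monomial to $x^{s-\one}$. It takes every smaller monomial to a smaller monomial or to zero.
So $\Tr(h)$ is homogeneous with leading monomial $x^{s-\one}$. By Lemma \ref{trace},
$$L_i(\Tr h)\leq\la_i-1-\tfrac1p.$$
The left side is an integer, so it is at most $\la_i-2$. In the same way, $R_i(\Tr h)\leq\mu_i-2$.
Thus $x^{s-\one}$ is a leading monomial of $M(\la-2\rho,\mu-2\rho)$ over $\F_p$, for all large $p$.

The part of $M(\la-2\rho,\mu-2\rho)$ of weight $\wt(s-\one)$ is the kernel of a finite integer matrix that does not depend on $p$.
Its columns are indexed by monomials. A monomial is the leading monomial of an element of the kernel if and only if its column lies in the span of the columns of the smaller monomials.
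This is a condition on ranks of submatrices, so it holds over $\Q$ if it holds over $\F_p$ for all large $p$.
\end{proof}

The next lemma is an asymmetric version of Thurston's theorem on integer valued norms \cite{Thu}. We include a proof.

\begin{lemma}\label{thurston}
Let $h:\Lambda_\R\to\R$ be concave and positively homogeneous, with $h(\Lambda)\subset\Z$. Then $h$ is the minimum of finitely many integral linear forms.
\end{lemma}

\begin{proof}
For $z\in\Lambda$, consider the directional derivative
$$D_zh(y):=\lim_{n\to\infty}\big(h(nz+y)-nh(z)\big).$$
Since $h$ is superadditive, this sequence is nondecreasing and lies between $h(y)$ and $-h(-y)$.
The function $D_zh$ is again concave, positively homogeneous, and integer valued on $\Lambda$, and we have $D_zh\geq h$.
It is linear along $z$ with slope $h(z)$, meaning that $D_zh(y+tz)=D_zh(y)+th(z)$ for all $y$ and all $t\in\R$.
If $h$ is linear along some other vector, then so is $D_zh$, with the same slope.

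Apply $D_z$, and then $D_b$ for each element $b$ of a basis of $\Lambda$. We obtain an integral linear form $\phi\geq h$ with $\phi(z)=h(z)$.
Any linear form $\phi\geq h$ satisfies $h(y)\leq\phi(y)\leq-h(-y)$ for all $y$, so only finitely many such forms are integral.
Their minimum agrees with $h$ on $\Lambda$, and hence everywhere by homogeneity and continuity.
\end{proof}

\begin{theorem}\label{cone}
We have $S=\cC\cap\Lambda$, and $\cC$ is cut out by finitely many integral linear forms $\phi$ with $\phi(\kappa)=1$.
\end{theorem}

\begin{proof}
If $z\in\cC\cap\Lambda$, then $z+\kappa$ lies in the interior of $\cC$ by Proposition \ref{forms}, so $z\in S$ by Proposition \ref{subtract}.

Define $h(z):=\max\{t\in\R \mid z-t\kappa\in\cC\}$. This is finite because $\kappa$ is an interior point and $\cC$ lies in the non-negative orthant.
The function $h$ is concave and positively homogeneous. It satisfies $h(z+t\kappa)=h(z)+t$, and $\cC$ is the set on which it is non-negative.

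Suppose that $h$ takes a non-integer value on $\Lambda$. After translating by a multiple of $\kappa$, we find $z\in\Lambda$ with $0<h(z)<1$.
Then $z$ lies in the interior of $\cC$ and $z-\kappa\notin\cC$, contradicting Proposition \ref{subtract}.
So Lemma \ref{thurston} applies. Each of the resulting forms satisfies $\phi(\kappa)\geq h(\kappa)=1$ and $\phi(-\kappa)\geq h(-\kappa)=-1$, so $\phi(\kappa)=1$.
\end{proof}

\section{Proofs}
We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{polytope}]
The set $P_{\la\mu}^\nu(\ell)$ is bounded because $s\geq0$ and $\wt(s)$ is fixed. Parts (1) and (2) follow from Lemma \ref{count} and Theorem \ref{cone}.

For part (3), let $(\la,\mu,s)\in\cC$. By Lemma \ref{symmetry}, we also have $(\mu,\la,s)\in\cC$.
Let $\phi$ be one of the forms in Theorem \ref{cone}. Since $\phi(\kappa)=1$, Equation \eqref{variation} says that the integer sequence
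$\delta_0,\ldots,\delta_{r+1}$, which begins and ends with zero, has total variation at most $2$.
So it is either zero or plus or minus the indicator function of an interval $[i,j]$. The function
$$\eta\mapsto\phi(\eta,\la+\mu-\eta,s)$$
is therefore either constant, or a constant plus or minus $\eta_{[i,j]}$. It is non-negative at $\eta=\la$ and at $\eta=\mu$.
Since $\la'_{[i,j]}$ lies between $\la_{[i,j]}$ and $\mu_{[i,j]}$, it is non-negative at $\eta=\la'$. Hence $(\la',\mu',s)\in\cC$.
The remaining conditions defining the polytope involve $\la$ and $\mu$ only through their sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lc} and Corollary \ref{quantum}]
If $(\la,\mu)\preceq(\la',\mu')$, then taking $[i,j]=[i,i]$ and $[i,j]=[1,r]$ shows that $\la'$ and $\mu'$ are dominant with $|\la'|,|\mu'|\leq\ell$.
The inequality now follows from parts (1) and (3) of Theorem \ref{polytope}.
For $i\leq j\leq k\leq l$ with $j+k=i+l$, we have
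$$(\la+i\eta,\la+l\eta)\preceq(\la+j\eta,\la+k\eta),$$
which gives strong log concavity. Corollary \ref{quantum} follows by Remark \ref{GW}.
\end{proof}

\begin{remark}
The inclusion of polytopes preserves the coordinate $s_\theta$. So the inequality of Theorem \ref{lc} also holds for the differences
$N_{\la\mu}^\nu(\ell+1)-N_{\la\mu}^\nu(\ell)$ and $c_{\la\mu}^\nu-N_{\la\mu}^\nu(\ell)$.
\end{remark}

For the remaining statements, we add the level as a coordinate. Write $\nu=\la+\mu-\wt(s)$, and define
$$\widehat\cC:=\{(\la,\mu,s,\ell) \mid (\la,\mu,s)\in\cC \text{ and } s_\theta+|\nu|\leq\ell\}.$$

\begin{proof}[Proof of Corollary \ref{genus}]
We first check that, at every lattice point of $\widehat\cC$, the weight $\nu$ is dominant and $|\la|,|\mu|,|\nu|\leq\ell$.
Such a point comes from a nonzero vector $v\in V_\la[\nu-\mu]$ that is killed by each $e_i^{\mu_i+1}$ and by $e_\theta^{s_\theta+1}$.
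The representation theory of $\mathfrak{sl}_2$ gives $\nu_i-\mu_i\geq-\mu_i$ and $|\nu|-|\mu|\geq-s_\theta$.
So $\nu$ is dominant and $|\mu|\leq\ell$. We have $|\la|\leq\ell$ by Lemma \ref{symmetry}, and $|\nu|\leq\ell$ because $s_\theta\geq0$.
Since $\widehat\cC$ is a rational cone, the same inequalities hold at all of its real points.

Choose a connected trivalent graph with first Betti number $g$ and $k$ legs. Consider the labelings of its half-edges by dominant weights of level at most $\ell$
in which the legs carry $\la^1,\ldots,\la^k$ and the two halves of each edge carry dual weights. By the factorization theorem \cite{TUY},
the dimension of the space of conformal blocks is the sum, over these labelings, of the product over the vertices of $N_{\la\mu}^\nu(\ell)$,
where $\la,\mu,\nu^*$ are the labels at the vertex.

Take a product of copies of $\widehat\cC$, one for each vertex. Impose the linear equations which say that all of the levels agree and that
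the two halves of each edge carry dual weights. By Theorem \ref{polytope}(1) and the previous paragraphs, the resulting cone has bounded fibers with the required numbers of lattice points.
\end{proof}

The spaces in the proof of Lemma \ref{count} form a multigraded algebra
$$\mathcal{A}:=\bigoplus_{\la,\mu,\nu,\ell}\big\{f\in M(\la,\mu) \;\big|\; f \text{ has weight } \la+\mu-\nu \text{ and } \deg_{x_\theta}f\leq\ell-|\nu|\big\},$$
the algebra of three-point conformal blocks.

\begin{corollary}\label{toric}
The algebra $\mathcal{A}$ has a flat degeneration, compatible with the multigrading, to the semigroup algebra of the lattice points of $\widehat\cC$.
This semigroup algebra is normal and Gorenstein.
\end{corollary}

\begin{proof}
By Theorem \ref{cone}, the algebra spanned by the leading monomials of $\mathcal{A}$ is this semigroup algebra, which is finitely generated and normal.
A finitely generated algebra of leading monomials is a flat degeneration of the original algebra \cite{CHV}.
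The inequalities that define $\widehat\cC$ are integral, and they all take the value $1$ at $(\kappa,2r+2)$.
So the interior lattice points of $\widehat\cC$ are exactly the translates of all of its lattice points by $(\kappa,2r+2)$.
This is the Danilov--Stanley criterion for the Gorenstein property \cite[Theorem 6.3.5]{BH}.
\end{proof}

\begin{remark}
Manon \cite{Man} degenerates the algebra of conformal blocks of any marked curve to a ring of torus invariants in a tensor power of the three-point algebra.
This reduces the construction of toric degenerations for Cox rings of moduli of parabolic bundles to the three-point case.
Corollary \ref{toric} supplies that case for $SL_{r+1}$ and $Sp_{2r}$.
\end{remark}

\appendix
\section{Appendix: The cone for $SL_3$}
For $G=SL_3$, the cone $\cC$ is defined by $s\geq0$ together with the inequalities
\begin{gather*}
s_{12}\leq\min(\la_1,\mu_1),\qquad s_{23}\leq\min(\la_2,\mu_2),\qquad s_{12}+s_{13}+s_{23}\leq\min(|\la|,|\mu|),\\
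2s_{12}+s_{13}\leq\la_1+\mu_1,\qquad 2s_{23}+s_{13}\leq\la_2+\mu_2.
\end{gather*}
Indeed, the inequalities that involve $s_{13}$ say that
$$s_{13}\leq\min(\la_1-s_{12},\,\mu_2-s_{23})+\min(\la_2-s_{23},\,\mu_1-s_{12}).$$
So every integer solution is a sum of the elements in Lemma \ref{minors}, and hence lies in $S$.
For fixed $\la,\mu,\nu$, a solution is determined by $s_{13}$, and $s_{13}+|\nu|$ runs over the interval of threshold levels found in \cite{BMW}.
That interval contains $c_{\la\mu}^\nu$ integers, so $S$ has no other elements.

For example, if $\la=\mu=\nu=\rho$, then the two solutions are the exponents of $x_{12}x_{23}$ and of $x_{13}$.
They correspond to the two copies of the adjoint representation in its tensor square, which first appear at levels $2$ and $3$.

\end{document}
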